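\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,geometry,hyperref}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Cu}{\mathscr{C}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\title{Generic rigidity of rational surface automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

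\begin{abstract}
Outside a nowhere dense Zariski closed set of plane Cremona transformations of degree $d \geq 2$, we prove that every map conjugate to an automorphism is rigid, has no periodic curve, and has bounded height up to conjugacy. We find the growth rate of the number of these automorphisms and prove that they equidistribute.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A plane Cremona transformation lifts to an automorphism of a rational surface when the orbits of the base points of its inverse end on its own base points. This imposes as many conditions as there are parameters, so one expects isolated solutions. However, the standard constructions use some extra structure, such as an invariant cubic \cite{Mc, Di, Ue} or a supply of involutions \cite{Bl, Le}, and automorphisms can move in families of any dimension \cite{BK2}. Following \cite{DG}, Grivaux \cite{Gr} attached to an automorphism $\varphi$ of a rational surface $X$ its number of moduli $\mathrm{m}(X,\varphi)$, bounded it in several classes of examples, and exhibited rigid automorphisms of positive entropy. In this paper we show that, in every degree, rigidity is the rule.

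\medskip
Let $\Bir_d$ be the variety of plane Cremona transformations of degree exactly $d$. A \emph{regular model} of a map $f$ is an automorphism of a smooth projective surface together with a birational conjugacy to $f$. If there is one, $f$ is \emph{regularizable}. Our main result (\emph{see} Theorem \ref{rigid}) is the following.

\begin{theoalph}\label{A}
For every $d \geq 2$ there is a dense Zariski open subset $\mathscr{U}$ of $\Bir_d$ with the following property. Every regularizable map in $\mathscr{U}$ has a smallest regular model $(X,\varphi)$. The automorphism $\varphi$ has positive entropy, has no periodic curve, and is rigid, that is $\mathrm{m}(X,\varphi)=0$.
\end{theoalph}

The set $\mathscr{U}$ does not depend on the Picard number of $X$, which is unbounded. So the countably many positive-dimensional families of minimal automorphisms of degree $d$ all lie in a single nowhere dense Zariski closed set.

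\medskip
We deduce Theorem \ref{A} from an arithmetic statement. Fix an irreducible component of $\Bir_d$ and let $r$ be the number of base points of its general member. General members with numbered base points, taken up to linear conjugacy, form a variety $\Lambda$ of dimension $2r$ defined over $\QQ$ (\S \ref{marked}). Call $f$ \emph{postcritically finite} if the base points of $f^{-1}$ have finite forward orbits and those of $f$ have finite backward orbits. The next result is proved in Theorems \ref{height} and \ref{rigid}.

\begin{theoalph}\label{B}
There is a dense Zariski open subset $U$ of $\Lambda$ whose postcritically finite points are defined over $\Qb$ and have bounded height. Every regularizable point of $U$ is postcritically finite. In particular, for every $D$, only finitely many regularizable points of $U$ are defined over number fields of degree at most $D$.
\end{theoalph}

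These statements are far from empty. Let $\mathcal{A}_n \subset \Lambda$ be the set of maps realizing some orbit data whose $r$ orbits have length at most $n$. Such maps lift to automorphisms. By a \emph{family} in $\mathcal{A}_n$ we mean an irreducible component of the set of maps realizing one of these orbit data. In Theorems \ref{count} and \ref{equi} we prove:

\begin{theoalph}\label{C}
The set $\mathcal{A}_n \cap U$ has $d^{\,rn+o(n)}$ elements, whereas only $O(n^r d^{(r-1/2)n})$ families in $\mathcal{A}_n$ do not meet $U$. The uniform measures on $\mathcal{A}_n \cap U$ converge to a probability measure on $\Lambda(\CC)$. So do the Galois orbits of any generic sequence of postcritically finite parameters.
\end{theoalph}

Thus all but an exponentially small proportion of the families are single rigid automorphisms without periodic curves, and these are Zariski dense in $\Bir_d$. The first examples without periodic curves are due to Lesieutre \cite{Le}; earlier, Bedford and Kim \cite{BK1} had found examples without invariant curves.

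\medskip
The three theorems are modelled on results about postcritically finite maps of $\PP^1$: Thurston's rigidity theorem \cite{DH}, the height bound of \cite{BIJL}, and equidistribution \cite{FG, YZ}. The analogy is incomplete in one respect. In dimension one the exceptions are the flexible Latt\`es maps, whereas we do not describe the complement of $U$. We also make no claim that the rigid pairs in $U$ are infinitesimally rigid.

\medskip
The proof compares two inequalities. The first says that, on a Zariski open set, the points of a finite orbit have height at most a constant times the height of the map. Inequalities of this kind are known for periodic orbits contained in a suitable open subset of the phase space \cite{Wa, Xi2, MS}; we need one for all finite orbits. The second says that the $k$-th iterates of the base points have height much larger than the height of the map. As in \cite{GTV}, this is a question of bigness of a line bundle on the parameter space, and it is the main difficulty.

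\medskip
To settle it we perturb one of McMullen's automorphisms modulo a prime. Over a finite field every point is periodic, so an orbit which narrowly misses a base point comes back close to a base point, in the future and in the past. A dimension count over a ring of integers shows that the $2r$ resulting directions of approach are independent parameters. This gives the required intersection numbers. It also lets us steer the orbits until they close up, which gives Theorem \ref{C}. The idea of lifting isolated solutions from characteristic $p$ is taken from Xie's work on periodic points \cite{Xi1}.

\section{Preliminary results}

\subsection{Marked Cremona transformations}\label{marked} $ $

\medskip
-- A Cremona map $f$ of degree $d \geq 2$ is \emph{ordinary} if neither $f$ nor $f^{-1}$ has infinitely near base points. A \emph{marking} is a numbering $b_1, \dots, b_r$ of the base points of $f$ and $a_1, \dots, a_r$ of those of $f^{-1}$. Then $f$ lifts to an isomorphism $\mathrm{Bl}_b\, \PP^2 \to \mathrm{Bl}_a\, \PP^2$. If $H$ is the class of a line and $B_i$, $A_l$ are the exceptional classes, we have
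\[
f_* H = dH - \sum_l m'_l A_l, \qquad f_* B_i = m_i H - \sum_l m_{il} A_l,
\]
with $1 \leq m_i, m'_l \leq d-1$. These integers form the \emph{type} of $f$. The curve contracted by $f$ to $a_l$ is denoted by $\Sigma_l$.

\medskip
-- Since $(-1)$-curves are stable under deformation, the marked maps of a given type form a $\PGL_3$-torsor over a Zariski open subset of $(\PP^2)^r$, via $f \mapsto b$. We fix a type, and let $\Lambda$ be the variety of those maps for which $(b_1,b_2,b_3,a_1)$ is the standard projective frame. It is defined over $\QQ$, smooth, geometrically irreducible and of dimension $2r$. We write $f_t$ for the map attached to $t \in \Lambda$.

\medskip
-- Deforming a resolution shows that every Cremona map is a limit of ordinary maps of the same degree. Hence each irreducible component of $\Bir_d$ is dominated by $\PGL_3 \times \Lambda$, acting by conjugation, for some type (\emph{see} \cite{BCM}).

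\medskip
-- For $k>0$ we say that $f^k$ is \emph{defined at} $x$ if $f$ is regular at $x, f(x), \dots, f^{k-1}(x)$, and similarly for $k<0$. Orbits are followed as long as they are defined, so an orbit reaching a base point is finite.

\medskip
-- The map $f$ \emph{realizes the orbit data} $(\tau, n_1, \dots, n_r)$, where $\tau$ is a permutation, if for all $i$ it is a local isomorphism at $a_i, \dots, f^{n_i-2}(a_i)$ and $f^{n_i-1}(a_i)=b_{\tau(i)}$. These orbits are then disjoint, and $f$ lifts to an automorphism of the surface obtained by blowing them up.

\medskip
-- We embed $\Lambda$ in a projective space by the Segre product of the coefficients of $f$ and $f^{-1}$ and of the points $a_i$, $b_i$. Let $\overline{\Lambda}$ be its closure and $\mathcal{H}$ the hyperplane class. By induction on $k$, the points $f^k(a_i)$ and $f^{-k}(b_i)$ are given, wherever they are defined, by integral forms whose degrees are $O(d^k)$ and whose coefficients have logarithmic size $O(d^k)$.

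\subsection{Heights}\label{heights} $ $

\medskip
-- The letter $h$ denotes the Weil height on a projective space, and the sum of the heights on a product. Pull-backs by rational maps are always taken on a model where these maps are regular.

\medskip
-- If a multiple of a divisor is effective, its height is bounded below outside the support. We use the following consequence. Let $Z$ be an irreducible variety dominating $\Lambda$, let $\phi_j \colon Z \dashrightarrow \PP^2$ be rational maps, and assume that $\sum c_j \phi_j^*H$ is big on the generic fiber. Then $\sum c_j \phi_j^*H + C\mathcal{H}$ has an effective multiple for $C$ large. Hence, on a dense open subset $Z^{\circ}$ and after increasing $C$,
\begin{equation}\label{machine}
\sum c_j\, h(\phi_j(z)) \geq -C\,(h(t)+1),
\end{equation}
where $t$ is the image of $z$. Moreover $\sum c_j \phi_j^*H$ has nonnegative degree on every complex curve which meets $Z^\circ$ and lies in a fiber over $\Lambda$.

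\medskip
-- Siu's criterion \cite[Thm. 2.2.15]{La} states that if $L$ and $M$ are nef on a projective variety of dimension $m$ and $L^m > m\, L^{m-1} \cdot M$, then $L-M$ is big.

\section{Automorphisms preserving a cuspidal cubic}

\subsection{An element of the Weyl group}
Let $n_0$ be a large integer. Put $n_i=n_0+i$ and $N=n_1+\dots+n_r$. Consider the lattice $\mathbb{Z}^{1,N}$ with basis $e_0$ and $e_{i,j}$ ($1 \leq j \leq n_i$), and with canonical vector $\kappa=-3e_0+\sum e_{i,j}$. Define
\[
w(e_0)=de_0-\sum_l m'_l\, e_{l,1}, \quad w(e_{i,n_i})=m_i e_0-\sum_l m_{il}\, e_{l,1}, \quad w(e_{i,j})=e_{i,j+1} \ \ (j<n_i).
\]
This is the element of the Weyl group $W_N$ given by a Cremona map, composed with a permutation.

\begin{lem}\label{lattice}
For $n_0$ large, $w$ has an eigenvalue $\lambda>1$, and $\lambda \to d$ as $n_0 \to \infty$. Let $v^{\pm}$ satisfy $w^{\mp 1}v^{\pm}=\lambda v^{\pm}$ and $v^{\pm} \cdot e_0=1$. Then:
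\begin{enumerate}
\item[(i)] $v^{\pm} \cdot e_{i,j}>0$ for all $i$, $j$;
\item[(ii)] $w^k(e_{i,n_i}) \neq e_{l,n_l}$ for all $i$, $l$ and all $k \geq 1$;
\item[(iii)] no lattice vector $\gamma$ with $(\gamma^2, \kappa \cdot \gamma)=(-1,-1)$ or $(-2,0)$ is orthogonal to $v^+$ or to $v^-$. In particular, no such vector is periodic.
\end{enumerate}
\end{lem}

\begin{proof}
Write $v=e_0-\sum v_{i,j}e_{i,j}$ and $z_i=v_{i,n_i}$. The equation $wv=xv$ reads
\[
x=d-\sum_i m_i z_i, \qquad v_{l,j}=x^{-j}\Big(m'_l-\sum_i m_{il}z_i\Big).
\]
For $|x-d| \leq 1/2$, the equations with $j=n_l$ have a unique solution $z(x)=O(x^{-n_0})$. The intermediate value theorem then gives an eigenvalue $\lambda=d+o(1)$. As $w^{-1}$ has the same shape as $w$, we obtain
\begin{equation}\label{eigen}
v^- \cdot e_{i,j}=(m'_i+o(1))\,\lambda^{-j}, \qquad v^+ \cdot e_{i,j}=(m_i+o(1))\,\lambda^{j-n_i-1}.
\end{equation}
This proves (i), and shows that $v^+ \cdot v^- \to 1$. Pairing an equality in (ii) with $v^+$ would give $\lambda^k(m_i+o(1))=m_l+o(1)$, which is impossible since $m_l \leq d-1$.

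\medskip
We prove (iii). The only eigenvalues of $w$ off the unit circle are $\lambda^{\pm 1}$, so $v^+$ and $v^-$ are Galois conjugate. Hence $\gamma$ is orthogonal to both, and so are its iterates. The orthogonal of $v^+$ and $v^-$ is negative definite, and the projection of $e_0$ on it has square $1-2/(v^+ \cdot v^-)=-1+o(1)$. By Cauchy--Schwarz, $|\gamma \cdot e_0| \leq 1$.

Suppose that $\gamma \cdot e_0=\pm 1$. Then $\gamma \mp e_0$ is a signed sum of at most three basis vectors $e_p$. Since $v^+ \cdot e_p \leq 1-1/d+o(1)$, at least two of them satisfy $v^+ \cdot e_p \geq 1/(3d)$. The same holds for $v^-$. So some $e_p$ satisfies both inequalities, which contradicts \eqref{eigen}.

Therefore all iterates of $\gamma$ are orthogonal to $e_0$. By (i) they have the form $e_p-e_q$. When $p$ reaches some $(i,n_i)$, the index $q$ must have this form too, and the next iterate is $e_{l,1}-e_{l',1}$ with $l \neq l'$. Repeating the argument gives $n_l=n_{l'}$, a contradiction.
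\end{proof}

\subsection{Transversality}
We use McMullen's realization theorem \cite[\S 7]{Mc}. \emph{Let $w \in W_N$ have spectral radius $\lambda>1$ and no periodic root, and let $\delta$ be a conjugate of $\lambda$. Then there are $N$ distinct smooth points on a cuspidal cubic, and an automorphism $g$ of their blowup $\pi \colon X \to \PP^2$, such that $g_*=w$ and $g$ preserves the strict transform $\Cu$ of the cubic with multiplier $\delta$.} The pair $(X,g)$ is defined over a number field. We take $\delta=\lambda^{-1}$.

\medskip
The restriction map $\rho \colon \kappa^{\perp} \to \mathrm{Pic}^0(\Cu)=\CC$ satisfies $\rho \circ w=\delta \rho$, so it is the product with a nonzero multiple of $v^-$. By Lemma \ref{lattice} (iii), no three of the $N$ points are collinear. Thus, in suitable coordinates, $g$ induces a map $f_{t_0}$ with $t_0 \in \Lambda$, which realizes the orbit data $(\mathrm{id},n_1,\dots,n_r)$. We denote by $E_i \subset X$ the exceptional curve over $b_i$, and put $\EE=E_1 \cup \dots \cup E_r$.

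\medskip
The only periodic irreducible curve is $\Cu$. Indeed any other one is orthogonal to $v^{\pm}$, so it has negative square, and it meets $\Cu=-\mathrm{K}_X$ nonnegatively. It would be a $(-1)$-curve or a $(-2)$-curve, contrary to Lemma \ref{lattice} (iii).

\medskip
Let $s$ be a coordinate on the normalization of $\Cu$, vanishing at the cusp and such that $s \circ g=\delta^{-1}s$. Near the cusp, $\Cu$ has equation $\phi=y^2-x^3$, with $x=s^2$ and $y=s^3$ on $\Cu$. So $\mathrm{d}g$ has eigenvalues $\delta^{-2}$ and $\delta^{-3}$ there, and $g^*$ multiplies the conormal vector $\phi$ by $\delta^{-6}$. The conormal bundle has degree $N-9$. Hence at the other fixed point $P$ of $\Cu$, given by $s=\infty$, the multipliers are $\delta$ along $\Cu$ and $\delta^{3-N}$ transversally. In short, \emph{the cusp is a source and $P$ is a saddle}.

\medskip
For $t$ near $t_0$ put $b'_i=f_t^{\,n_i-1}(a_i)$. Blow up the points $f_t^j(a_i)$ with $j \leq n_i-2$. Blowing up in addition the points $b_i$ gives a family $\mathfrak{X}$, and blowing up instead the points $b'_i$ gives a family $\mathfrak{X}'$. Both specialize to $X$, and $f_t$ lifts to an isomorphism $F \colon \mathfrak{X} \to \mathfrak{X}'$ which specializes to $g$. Using affine coordinates near the $b_i$, put $\Phi(t)=(b'_i-b_i)_{i} \in (\mathbb{A}^2)^r$.

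\begin{pro}\label{etale}
The map $\Phi$ is \'etale at $t_0$.
\end{pro}

\begin{proof}
A vector in the kernel of $\mathrm{d}\Phi$ gives a first-order deformation of the pair $(X,g)$. Its class in $\mathrm{H}^1(X,\mathrm{T}X)$ is $g$-invariant. The obstruction to extending $\Cu$ in a locally trivial way is the image of this class in $\mathrm{H}^1(\Cu, J \cdot \mathrm{N}_{\Cu/X})$, where $J=(s^3,s^4)$ is the Jacobian ideal. This sheaf is the direct image of a line bundle of degree $6-N$ on $\PP^1$, generated at the cusp by $s^3/\phi$, on which $g^*$ acts by $\delta^3$. So the eigenvalues of $g^*$ on its first cohomology group are the numbers $\delta^{3+j}$ with $1 \leq j \leq N-7$. None is $1$, and the obstruction vanishes.

The extension of $\Cu$ is unique because $\mathrm{H}^0(\Cu,\mathrm{N}_{\Cu/X})=0$, so it is invariant. Its image is an equisingular first-order deformation of the cuspidal cubic, which is trivial after a projective change of coordinates. The $N$ points now move on a fixed cubic. The restriction map becomes $\rho+\sigma \rho'$ with $\sigma^2=0$, and is an eigenvector of $w$ for an eigenvalue $\delta+\sigma \delta'$. Since $\delta$ is a simple eigenvalue, $\rho'$ is proportional to $\rho$. Thus the configuration is constant up to automorphisms of the cubic, which come from $\PGL_3$. As the frame is normalized and $X$ has no nonzero vector field, the tangent vector is zero.
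\end{proof}

\begin{rem}
This is a variant of the computation of \cite[Thm. A]{Gr}, which we do not use. The eigenvalues found here differ from those listed there by the factor $\delta$ through which $g$ acts on the two-form with polar divisor $\Cu$.
\end{rem}

\subsection{Returns to the exceptional curves}
By Lemma \ref{lattice}, the curves $E_i$ and $g^{-k}(E_l)$ are distinct for $k \geq 1$, and their intersection number is comparable to $\lambda^k$ for $k$ large.

\begin{lem}\label{infinite}
For all $i$ and $l$, the set $\bigcup_{k \geq 1} E_i \cap g^{-k}(E_l)$ is infinite.
\end{lem}

\begin{proof}
Suppose it has $m$ elements. For each large $k$, one of them carries a local intersection number at least $c\lambda^k$, with $c>0$ fixed. Among $m+1$ consecutive values of $k$, two values $k<k'$ give the same point. The smooth curves $g^{-k}(E_l)$ and $g^{-k'}(E_l)$ have contact at least $c\lambda^k$ with $E_i$ at this point, hence with each other. But their intersection number is $E_l \cdot g^{k'-k}(E_l)$, which is bounded.
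\end{proof}

The next proposition separates the future from the past. Its proof follows the method of \cite{BD, DF}.

\begin{pro}\label{finite}
The set $\mathscr{B}$ of points of $\EE$ whose forward and backward orbits both return to $\EE$ is finite.
\end{pro}

\begin{proof}
The set $\mathscr{B}$ consists of algebraic points, and is Galois stable over a field of definition. Assume that $\mathscr{B} \cap E_i$ is infinite. For each $k \neq 0$, only finitely many points of $E_i$ return to $\EE$ at time $k$.

\medskip
\underline{\textit{Heights}}. Let $\hat h^{\pm}$ be the canonical heights attached to $v^{\pm}$, so that $\hat h^{\pm} \circ g=\lambda^{\pm 1}\hat h^{\pm}$. The nef and big class $v^++v^-$ vanishes on no curve other than $\Cu$, so $v^++v^--\eta\, \Cu$ is ample for small $\eta>0$ (\emph{see} \cite{Ka}). Hence $h \circ \pi \leq C(\hat h^++\hat h^-)+C$ outside $\Cu$. On each $E_l \simeq \PP^1$ we have $\hat h^+=c_l \hat h^-+O(1)$ with $c_l>0$. If $x \in E_i$ and $g^k(x) \in E_l$, this gives
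\[
\lambda^k \hat h^+(x)=c_l c_i^{-1}\lambda^{-k}\hat h^+(x)+O(1).
\]
For $k$ large we get $\hat h^+(x)=O(\lambda^{-k})$ and $\hat h^-(x)=O(1)$. If $x \notin \Cu$, the heights $h(\pi g^j(x))$ for $0 \leq j \leq k$ are therefore bounded independently of $x$, $j$ and $k$.

So Proposition \ref{criterion} applies to the maps $\pi g^j \colon E_i \to \PP^2$, whose degrees tend to infinity. Let $T^{\pm}$ be the Green currents, of classes $v^{\pm}$. They have continuous potentials, and for a smooth closed form $\omega$ the potentials of $\lambda^{-j}g^{j*}\omega$ converge uniformly to those of a multiple of $T^+$ \cite{Ca, DS}. We conclude that the Galois orbits in $\mathscr{B} \cap E_i$ equidistribute to a positive multiple of $T^+_{|E_i}$.

\medskip
\underline{\textit{Dynamics}}. The point $E_i \cap \Cu$ is not $P$, since $E_i$ and $g^{-1}(E_i)$ are disjoint. So on a small disc $\Delta \subset E_i$ around it, $g^{-k}$ converges uniformly to the cusp. Hence $\Delta \cap \mathscr{B}$ is finite, and $T^+$ vanishes on $\Delta$.

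The disc $\Delta$ is transverse to the stable curve of $P$. By the inclination lemma, $\xi^*T^+=0$, where $\xi \colon \CC \to X$ parametrizes the unstable curve of $P$. Also $\xi^*T^-=0$, because $g$ expands $\xi$ and $g^*T^-=\lambda^{-1}T^-$. We conclude with an argument of Dinh--Sibony and Moncet (\emph{see} \cite{CD}). Write
\[
T^++T^-=\Omega+\eta[\Cu]-\mathrm{dd}^c\big(\eta \log \|s_{\Cu}\|-u\big),
\]
with $\Omega$ a K\"ahler form, $u$ continuous and $s_{\Cu}$ a section defining $\Cu$. The function $(\eta \log\|s_{\Cu}\|-u) \circ \xi$ is subharmonic and bounded above on $\CC$, hence constant. This forces $\xi^*\Omega=0$, which is absurd.
\end{proof}

\begin{defi}
An \emph{excursion} of duration $k \geq 1$ is an orbit segment $x, g(x), \dots, g^k(x)$ whose only points in $\EE$ are the first and the last.
\end{defi}

An excursion is determined by either of its endpoints.

\begin{cor}\label{excursions} $ $
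\begin{enumerate}
\item[(i)] For all $i$ and $l$ there are infinitely many excursions from $E_i$ to $E_l$ whose full orbit meets $\EE$ at no other time.
\item[(ii)] For all $i$ and all $\lambda' \in (1,\lambda)$, there are $k$ and $l$ with at least $\lambda'^{\,k}+3$ excursions of duration $k$ from $E_i$ to $E_l$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $x \in \EE$ have an orbit meeting $\EE$ at three times or more. Then $x$ belongs to $\mathscr{B}$ or is joined to $\mathscr{B}$ by an excursion, so there are finitely many such $x$. Thus (i) follows from Lemma \ref{infinite}.

For (ii), let $\Gamma=g^k(E_i)$ with $k$ large. It is a smooth rational curve whose plane degree $e$ is comparable to $\lambda^k$. Since $\mathrm{K}_X \cdot \Gamma=-1$, it meets the $N$ exceptional curves of $\pi$ with total multiplicity $3e-1$. Projection from a general point of $\PP^2$ has total ramification $2e-2$ on $\Gamma$, and an intersection point of multiplicity $\mu$ contributes at least $\mu-1$. So there are at least $e+1$ distinct intersection points, and one exceptional curve carries at least $e/N$ of them. This curve is sent to some $E_l$ by fewer than $N$ iterations. Discarding the finitely many points above, we get (ii).
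\end{proof}

\section{Perturbation of the orbits modulo a prime}\label{perturb}

\subsection{Setting}
Fix $(X,g)$ as above and $\lambda' \in (1,\lambda)$. Using Corollary \ref{excursions}, choose:
\begin{enumerate}
\item[(a)] for each $i$, an excursion from a point $x_i \in E_i$ to a point $q_i \in E_i$, such that the backward orbit of $x_i$ never returns to $\EE$ (so $q_i \neq x_i$);
\item[(b)] for each pair $(i,l)$, five excursions from $E_i$ to $E_l$;
\item[(c)] for each $i$, at least $\lambda'^{\,k_i}+3$ excursions starting on $E_i$, of the same duration $k_i$ and ending on the same curve.
\end{enumerate}

Let $K$ be a number field of definition, which we enlarge when necessary. A neighborhood of $t_0$ in $\Lambda$, the isomorphism $F$ and the \'etale map $\Phi$ spread out over a ring $\mathcal{O}=\mathcal{O}_K[1/M]$. We may assume that $t_0$ is the only zero of $\Phi$ there. Choose a prime $\pp$ of $\mathcal{O}$, with residue field $\FF$, modulo which the chosen excursions remain excursions and distinct endpoints remain distinct. We also require that no other point of $E_i \cap g^{-k}(E_i)$ be congruent to $x_i$, where $k$ is the duration in (a). Reductions are denoted by a bar.

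Lemma \ref{lattice} still applies to $\bar g$. The new feature is that every point of $\bar X(\overline{\FF})$ is periodic. So \emph{every point of $\bar{\EE}(\overline{\FF})$ starts an excursion and ends an excursion}.

\medskip
Let $\widetilde{\Lambda}$ be the blowup of the $r$ loci $\{b'_i=b_i\}$. It is smooth over $\mathcal{O}$, of absolute dimension $2r+1$. The preimage of $t_0$ is $E_1 \times \dots \times E_r$, which contains the closed point $\bar x=(\bar x_1, \dots, \bar x_r)$. Near $\bar x$ we can write
\[
b'_i-b_i=\varepsilon_i\, \mathbf{x}_i,
\]
where $\varepsilon_i$ is a function and $\mathbf{x}_i$ is a nowhere vanishing vector. The equations $\varepsilon_1=\dots=\varepsilon_r=0$ define $\prod E_i$, and there the direction of $\mathbf{x}_i$ is the $i$-th projection. In particular $b'_i$ defines a section of $\mathfrak{X}$, and $b_i$ defines a section of $\mathfrak{X}'$, both with value $\bar x_i$ at $\bar x$.

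\subsection{Following an excursion}\label{follow}
Let $W$ be a scheme over $\widetilde{\Lambda}$, and $\bar y$ a closed point above $\bar x$. Let $z$ be a section of $\mathfrak{X}$ near $\bar y$ whose value at $\bar y$ starts an excursion of duration $k$, ending at $\bar q \in \bar E_l$. The families $\mathfrak{X}$ and $\mathfrak{X}'$ are identified away from the curves over $b_i$ and $b'_i$. So we can apply $F$ to $z$ $k$ times, and we get a section of $\mathfrak{X}'$ of the form
\[
F^k(z)=b'_l+\nu\, \mathbf{q}.
\]
Here $\mathbf{q}$ is a nowhere vanishing vector with direction $\bar q$ at $\bar y$, and $\nu$ is a function vanishing at $\bar y$. Assume that $\bar q \neq \bar x_l$ and that $\nu=y\,\varepsilon_l$ for a unit $y$. Then
\begin{equation}\label{pass}
b'_l+\nu\, \mathbf{q}=b_l+\varepsilon_l\,(\mathbf{x}_l+y\,\mathbf{q})
\end{equation}
is again a section of $\mathfrak{X}$. Its value at $\bar y$ is the point of $\bar E_l$ with direction $\mathbf{x}_l+y\,\mathbf{q}$. As $y$ varies, this point runs over $\bar E_l \setminus \{\bar x_l, \bar q\}$. The same construction applies to backward excursions, with the roles of $\mathfrak{X}$ and $\mathfrak{X}'$ exchanged.

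\medskip
Consider a point of $W$ where $z$ is not on the curve over a $b_i$ and where $\nu \neq 0$. Then \emph{$f$ is a local isomorphism at the first $k$ points of the plane orbit of $z$}. Indeed, an orbit meeting a curve $\Sigma_j$ or a blown-up point stays on the exceptional curves until it reaches the one over $b'_j$. This can only happen at time $k$, and would give $\nu=0$.

\begin{defi}
A \emph{chart} is a reduced $\mathcal{O}$-scheme $W$ of finite type with a morphism to $\widetilde{\Lambda}$, together with sections $z_i^+$ of $\mathfrak{X}$ and $z_i^-$ of $\mathfrak{X}'$ for $1 \leq i \leq r$, such that:
\begin{enumerate}
\item[(1)] All irreducible components of $W$ have dimension at least $2r+1$.
\item[(2)] The reduced fiber $W_{\pp}$ is a nonempty open subset of $\mathbb{G}_m^{2r}$, with coordinates $y_i^{\pm}$. It is mapped to $\bar x$, and it is the zero set of each $\varepsilon_i$.
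\item[(3)] On $W_{\pp}$, the section $z_i^{\pm}$ is a parametrization of degree one of some $\bar E_l$ by the coordinate $y_i^{\pm}$.
\item[(4)] In characteristic zero, $z_i^+$ is a fixed forward iterate of $a_i$ and $z_i^-$ is a fixed backward iterate of $b_i$. They are reached through points where $f$, respectively $f^{-1}$, is a local isomorphism, and they lie on no exceptional curve.
\end{enumerate}
\end{defi}

\subsection{Independence of the directions of approach}

\begin{pro}\label{chart}
There is an irreducible chart which is birational to $\widetilde{\Lambda}$.
\end{pro}

\begin{proof}
Work on a small neighborhood $S$ of $\bar x$. Following the excursion (a) with the section $b'_i$ gives a function $\nu_i^+$. Following backwards, with the section $b_i$, the excursion of $\bar g$ which ends at $\bar x_i$ gives a function $\nu_i^-$. This second excursion starts on some curve $\bar E_{l(i)}$. It does not start at $\bar x_{l(i)}$, for otherwise $\bar x_i=\bar q_{l(i)}$, whence $l(i)=i$ and $\bar x_i=\bar q_i$.

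On $\prod E_i$, the functions $\nu_i^{\pm}$ are equations for the intersection of the $i$-th factor with an iterate of a component of $\EE$. They are nonzero modulo $\pp$ by Lemma \ref{lattice} (ii). In characteristic zero, the only zero of $\nu_i^+$ near $\bar x_i$ is $x_i$, and $\nu_i^-(x_i) \neq 0$ by (a). So $\nu_i^+$ and $\nu_i^-$ have no common zero in characteristic zero near $\bar x_i$.

Define $W \subset S \times \mathbb{G}_m^{2r}$ by the $2r$ equations
\begin{equation}\label{equations}
\nu_i^+=y_i^+\,\varepsilon_i, \qquad \nu_i^-=y_i^-\,\varepsilon_{l(i)}.
\end{equation}
Its components have dimension at least $2r+1$. We claim that none of them lies in $\{\varepsilon_1 \cdots \varepsilon_r=0\}$.

\medskip
Let $J$ be a nonempty set of these equations, given by two sets of indices $J^+$ and $J^-$. Let $S_J \subset S$ be the locus where all the functions $\nu$ and $\varepsilon$ occurring in $J$ vanish. At least $m=\max(|J^+|,1)$ distinct functions $\varepsilon_i$ occur. Imposing the vanishing of the others brings us into $\prod E_i$, which has dimension $r+1$. There the functions $\nu$ cut out a locus of codimension $|J^+ \cup J^-|+\chi$, where $\chi=1$ if $J^+$ meets $J^-$ and $\chi=0$ otherwise. After shrinking $S$, Krull's theorem gives
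\[
\dim S_J \leq 2r+1-m-|J^+ \cup J^-|-\chi \leq 2r-|J^+|-|J^-|.
\]
For the last inequality, use $m \geq 1$ if $\chi=0$, and use $m=|J^+|$ if $\chi=1$.

Now consider the part of $W$ where the equations whose factor $\varepsilon$ vanishes are exactly those of $J$. It lies over $S_J$, and only the $|J^+|+|J^-|$ coordinates indexed by $J$ are free. So it has dimension at most $2r$. This proves the claim.

\medskip
Hence $W$ is irreducible and birational to $S$. Its fiber over $\bar x$ is $\mathbb{G}_m^{2r}$. For dimension reasons this is an irreducible component of the fiber over $\pp$, and of each divisor $\{\varepsilon_i=0\}$. Remove all the other components of these divisors, and define $z_i^{\pm}$ by \eqref{pass}. We obtain a chart.
\end{proof}

\begin{thm}\label{volume}
For the generic map of $\Lambda$, the orbits of the $a_i$ under $f$ and of the $b_i$ under $f^{-1}$ meet no base point and no contracted curve, and they are Zariski dense. Let
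\[
u_k \colon \Lambda \dashrightarrow (\PP^2)^{2r}, \qquad u_k(t)=\big(f_t^k(a_i),\, f_t^{-k}(b_i)\big)_{1 \leq i \leq r},
\]
and $L_k=u_k^*\mathcal{O}(1,\dots,1)$. Then $L_k^{2r} \geq c\,\lambda^{2rk}$ for some $c>0$ and all large $k$.
\end{thm}

\begin{proof}
Consider the chart of Proposition \ref{chart} at the generic point of $W_{\pp}$. There $z_i^{\pm}$ reduces to the generic point of some $\bar E_l$. By Lemma \ref{lattice} (ii), its later (respectively earlier) iterates under $\bar g$ never lie on $\bar{\EE}$, hence never on a curve contracted by $\pi$. So all these iterates are defined at that point of $W$, and they reduce to the iterates under $\bar g$. Together with (4), this proves the first assertion.

If one of the orbits lay in a curve, its reduction would too. The generic point of $\bar E_l$ would then be periodic or lie on a periodic curve. Periodic curves have negative square, so they are defined over $\overline{\FF}$. In both cases $\bar E_l$ would be periodic, contrary to Lemma \ref{lattice} (i).

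Let $Z_k$ be the closure of the image of $u_k$ in $(\PP^2_{\mathcal{O}})^{2r}$. It is flat over $\mathcal{O}$. The coordinates $y_i^{\pm}$ being independent, its fiber over $\pp$ contains a product of $2r$ plane curves of the form $\pi\,\bar g^{\,\pm(k-j)}(\bar E_l)$, with $j$ bounded. Each of them has degree comparable to $\lambda^k$. So the generic fiber of $Z_k$ has dimension $2r$ and degree at least $c\,\lambda^{2rk}$, and this degree is at most $L_k^{2r}$.
\end{proof}

\subsection{Closing the orbits}

\begin{lem}\label{steer}
Let $W$ be a chart, $\bar y \in W_{\pp}$ a closed point, and $z=z_i^+$. Assume that the excursion starting at $z(\bar y)$ ends at a point $\bar q \in \bar E_l$ different from $\bar x_l$, and let $\bar p \in \bar E_l \setminus \{\bar x_l,\bar q\}$. Then there are a chart $W' \to W$ and a point $\bar y'$ above $\bar y$ such that $z$ is replaced by its iterate at the end of the excursion, with value $\bar p$ at $\bar y'$. The other sections are unchanged. The same holds for $z_i^-$ and backward excursions.
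\end{lem}

\begin{proof}
Let $\nu$ be the function of \S \ref{follow}. On $W_{\pp}$ it vanishes near $\bar y$ exactly where $y_i^+$ takes its value at $\bar y$, by (3) and Lemma \ref{lattice} (ii). Shrink $W$ around $\bar y$ and put $W'=\{\nu=y'\varepsilon_l\} \subset W \times \mathbb{G}_m$. In $W'_{\pp}$ the coordinate $y_i^+$ is frozen and is replaced by $y'$. The result follows from \eqref{pass}.
\end{proof}

\begin{thm}\label{closing}
Let $U$ be a dense Zariski open subset of $\Lambda_{\Qb}$. There is $c>0$ such that, for all large $n$, the set $\mathcal{A}_n \cap U$ has at least $c\,\lambda'^{\,rn}$ elements.
\end{thm}

\begin{proof}
Start with the chart of Proposition \ref{chart}, and remove the closure of the part of its generic fiber lying outside $U$. This closure does not contain $W_{\pp}$, so we still have a chart. Choose $\bar y \in W_{\pp}$ such that Lemma \ref{steer} applies to each of the $2r$ sections; only finitely many values of each coordinate are excluded. Apply the lemma once to each section. Each of them can now be placed anywhere on some $\bar E_l$, with two exceptions.

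Next, make each $z_i^+$ follow a sequence of excursions taken from (c). At each step, at most two of them are excluded by their starting point and one by its endpoint. So a step of duration $k_l$ offers at least $\lambda'^{\,k_l}$ choices. For a suitable constant $C$, this gives at least $c\,\lambda'^{\,n}$ itineraries of total duration at most $n-C$, for each $i$.

Finally, for each $i$, place $z_i^+$ and $z_i^-$ at the start and at the end of one of the excursions (b). Of the five available, at most four are excluded. Let $d_i$ be its duration, and impose in the final chart the $2r$ equations
\[
F^{d_i}(z_i^+)=z_i^-, \qquad 1 \leq i \leq r.
\]
By (3) and Lemma \ref{lattice} (ii), the marked point is an isolated solution in the fiber over $\pp$. By (1), the solution scheme has dimension at least one at this point, so it contains a horizontal curve through it. Fix once and for all a place of $\Qb$ above $\pp$. We obtain a point $t \in U(\Qb)$ which reduces, at this place, to the marked point.

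By (4) and \S \ref{follow}, the map $f_t$ is a local isomorphism along the orbit of $a_i$ until this orbit reaches $b_i$. So $t \in \mathcal{A}_n$ if $C$ is large enough. The itineraries can be read off from the reductions of the orbits of $f_t$, so different choices give different parameters.
\end{proof}

\section{Heights and rigidity}

\subsection{Growth of curves}

\begin{lem}\label{generic}
Let $f$ be the generic map of $\Lambda$, over an algebraic closure of the function field.
\begin{enumerate}
\item[(i)] The divisor $D_k=f^{k*}H+f^{-k*}H-\frac14 d^k H$ is big for all $k \geq 1$.
\item[(ii)] For every irreducible curve $\Gamma$, there is $k \in \mathbb{Z}$ such that $f^k$ is defined at the generic point of $\Gamma$ and $\deg f^k(\Gamma)>2\deg \Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem \ref{volume}, $\deg f^k=d^k$. Hence $f^{k*}H \cdot f^{-k*}H=d^{2k}$, so that $D_k^2>0$ and $D_k \cdot H>0$. This proves (i).

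Suppose that a forward iterate of $\Gamma$ is a contracted curve $\Sigma_l$. The base points of $f^{-k}$ belong to the forward orbits of the $a_i$, which avoid $\Sigma_l$. So $\deg f^{-k}(\Sigma_l)=d^k \deg \Sigma_l$, and (ii) holds. The case where a backward iterate is contracted is symmetric.

Otherwise, if (ii) fails, all iterates of $\Gamma$ are curves of bounded degree. For $k$ large they all meet $D_k$ negatively. As $D_k$ is big, they are finite in number. Their union $\Gamma'$ is invariant, so $\deg \Gamma'=d \deg \Gamma'-\sum m_i\, \mathrm{mult}_{b_i}\Gamma'$. Thus $\Gamma'$ contains some $b_i$, and therefore its whole backward orbit. This contradicts Theorem \ref{volume}.
\end{proof}

\begin{pro}\label{maximum}
There are a dense Zariski open subset $U_0 \subset \Lambda$ and constants $C_0$, $T$ with the following properties.
\begin{enumerate}
\item[(i)] Let $t \in U_0(\Qb)$ and $x \in \PP^2(\Qb)$, with $h(x)>C_0(h(t)+1)$. Then for some $k$ with $|k| \leq T$, the map $f_t^k$ is defined at $x$ and $h(f_t^k(x)) \geq \frac54 h(x)$.
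\item[(ii)] Let $t \in U_0(\CC)$ and let $\Gamma$ be an irreducible plane curve. Then for some $k$ with $|k| \leq T$, the image $f_t^k(\Gamma)$ is a curve of degree at least $\frac54 \deg \Gamma$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $Z \subset \Lambda \times \PP^2$ be an irreducible subvariety over $\Qb$ which dominates $\Lambda$. By \eqref{machine}, one of the following holds on a dense open subset $Z^{\circ}$, on which the iterates involved are defined.
\begin{enumerate}
\item[--] If $Z$ has relative dimension $0$, then $Z^{\circ}$ is quasi-finite over $\Lambda$ and $h(x) \leq C(h(t)+1)$.
\item[--] If it has relative dimension $1$, then $h(f_t^k(x)) \geq 2h(x)-C(h(t)+1)$ for the integer $k$ given by Lemma \ref{generic} (ii).
\item[--] If $Z=\Lambda \times \PP^2$, then $h(f_t^k(x))+h(f_t^{-k}(x)) \geq 3h(x)-C(h(t)+1)$ as soon as $d^k \geq 12$, by Lemma \ref{generic} (i).
\end{enumerate}
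By noetherian induction, finitely many such sets $Z^{\circ}$ cover $U_0 \times \PP^2$ for some dense open set $U_0$. This gives (i). For (ii), the generic point of $\{t\} \times \Gamma$ lies in a set $Z^{\circ}$ of the second or third kind. By \S \ref{heights}, the corresponding inequality holds for degrees, with no error term.
\end{proof}

\subsection{The height bound}
From now on we fix $n_0$ such that $\lambda^{2r}>d^{2r-1}$, which is possible by Lemma \ref{lattice}. Since $u_k$ is given by forms of degree $O(d^k)$, we have $L_k^{2r-1} \cdot \mathcal{H}=O(d^{(2r-1)k})$. Theorem \ref{volume} gives
\begin{equation}\label{big}
L_k^{2r}\big/ d^{(2r-1)k} \longrightarrow \infty.
\end{equation}

\begin{thm}\label{height}
There are a dense Zariski open subset $U \subset U_0$, defined over $\QQ$, and a constant $C$ with the following property. Every postcritically finite $t \in U(\CC)$ is algebraic, and $t$ and all points in the orbits of the $a_i$ and $b_i$ have height at most $C$.
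\end{thm}

\begin{proof}
First let $t \in U_0(\Qb)$ be postcritically finite. The forward orbit of $a_i$ is a finite set. It is stable under $f_t$ and $f_t^{-1}$ wherever these maps are regular, because $f_t^{-1}$ is not regular at $a_i$. Apply Proposition \ref{maximum} (i) to a point of largest height in this set. We find that all its points have height at most $C_0(h(t)+1)$. The same holds for the backward orbit of $b_i$.

By \eqref{big} and Siu's criterion, we can fix $k$ and an integer $M \geq 2rC_0+1$ such that $L_k-M\mathcal{H}$ is big. So there is a dense open subset $U \subset U_0$ on which the iterates in $u_k$ are defined and $h(u_k(t)) \geq M h(t)-C_1$. Intersecting $U$ with its conjugates, we may assume it is defined over $\QQ$. For a postcritically finite $t \in U(\Qb)$ we get
\[
M h(t)-C_1 \leq 2rC_0\,(h(t)+1),
\]
so $h(t) \leq 2rC_0+C_1$. The bound for the orbits follows.

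Finally, the postcritically finite points of $U(\CC)$ form a countable union of constructible sets defined over $\QQ$. Such a set of positive dimension would contain algebraic points of unbounded height. So all these sets are finite, and consist of algebraic points.
\end{proof}

\subsection{Regular models}
Recall from \cite{Gr} that $\mathrm{m}(X,\varphi)=0$ if and only if, in every local deformation of $(X,\varphi)$ over a smooth base, all fibers are isomorphic to $(X,\varphi)$.

\begin{thm}\label{rigid}
Let $t \in U(\CC)$ be such that $f=f_t$ is regularizable. Then $f$ is postcritically finite. It has a regular model $(X,\varphi)$ without periodic curves, which is dominated by every other regular model. The automorphism $\varphi$ has positive entropy, and $\mathrm{m}(X,\varphi)=0$.
\end{thm}

\begin{proof}
Let $(Y,\varphi)$ be any regular model, and $\pi \colon Y \dashrightarrow \PP^2$ the conjugacy. Iterating Proposition \ref{maximum} (ii) shows that $\deg f^k$ grows exponentially. So $\varphi$ has positive entropy.

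If $\pi^{-1}$ contracts a plane curve $\Gamma$, it contracts every iterate of $\Gamma$ which is a plane curve. Choosing $\Gamma$ of maximal degree contradicts Proposition \ref{maximum} (ii). Hence $\pi$ is a morphism. In the same way, no strict transform of a plane curve is periodic.

In particular the strict transform of $\Sigma_l$ is not periodic, so its forward iterates are not all contracted by $\pi$. They are contracted to the points of the orbit of $a_l$ as long as this orbit is defined. So the orbit reaches a base point. By symmetry, $f$ is postcritically finite.

\medskip
Suppose that $Y$ contains a periodic irreducible curve $\Theta$. It is $\pi$-exceptional; let $e_{\Theta}$ be the total transform in $Y$ of the exceptional curve of the blowup creating it. The number $\varphi^*H \cdot e_{\Theta}$ is the multiplicity of $f$ at the center of this blowup. It is zero, since the curves over the $b_i$ are sent to plane curves and are not periodic. So $\varphi(e_{\Theta})$ is an effective $\pi$-exceptional divisor of square $-1$. Its only component meeting it negatively is $\varphi(\Theta)$, so it equals $e_{\varphi(\Theta)}$. It follows that $e_{\Theta}$ is periodic, and thus contains a periodic $(-1)$-curve. The iterates of this curve are $\pi$-exceptional $(-1)$-curves, so they are disjoint and can be contracted.

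After finitely many such contractions we reach a regular model $(X,\varphi)$ without periodic curves. Every irreducible curve of $X$ has an iterate which is the strict transform of a plane curve. It therefore appears on every regular model, and so every regular model dominates $X$.

\medskip
Consider a local deformation of $(X,\varphi)$ over a smooth base. The contractions $X \to \mathrm{Bl}_b\, \PP^2 \to \PP^2$ and $X \to \mathrm{Bl}_a\, \PP^2 \to \PP^2$ extend to it, and the action on the Picard group is constant. After normalizing the frame, we get a holomorphic map from the base to $U$. Its values are regularizable, hence algebraic by Theorem \ref{height}. So it is constant. Each fiber is then a regular model of $f$ with the same Picard number as $X$, hence is isomorphic to $(X,\varphi)$.
\end{proof}

Theorem \ref{B} follows from Theorems \ref{height} and \ref{rigid} and from Northcott's theorem. For Theorem \ref{A}, note that the image of $\PGL_3 \times U$ is constructible, so it contains a dense open subset of the corresponding component of $\Bir_d$.

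\section{Distribution of the automorphisms}

\begin{thm}\label{count}
The set $\mathcal{A}_n \cap U$ has $d^{\,rn+o(n)}$ elements. For every proper closed subset $Z \subset \Lambda$, the number of families in $\mathcal{A}_n$ contained in $Z$ is $O(n^r d^{(r-1/2)n})$.
\end{thm}

\begin{proof}
There are at most $r!\,n^r$ orbit data to consider. For each of them, the relation $f^{n_i-1}(a_i)=b_{\tau(i)}$ can be written $f^k(a_i)=f^{-l}(b_{\tau(i)})$ with $k, l \leq n/2$. So the maps realizing it form an open subset of a subvariety of $\overline{\Lambda}$ cut out by forms of degree $O(d^{n/2})$. By B\'ezout's inequality, such forms cut out $O(d^{mn/2})$ irreducible components on a fixed variety of dimension $m$. Taking $m \leq 2r-1$ gives the second assertion. By Theorem \ref{height}, the families meeting $U$ are points, so taking $m=2r$ gives the upper bound in the first.

The lower bound follows from Theorem \ref{closing}. Indeed \S \ref{perturb} applies to any large $n_0$, so $\lambda'$ can be taken arbitrarily close to $d$.
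\end{proof}

A sequence is \emph{generic} if every proper closed subset contains only finitely many of its terms. Let $\omega$ be the sum of the Fubini--Study forms on $(\PP^2)^{2r}$.

\begin{thm}\label{equi}
The measures $(u_k^*\omega)^{2r}/L_k^{2r}$ converge to a probability measure $\mu$ carried by $U(\CC)$. The Galois orbits of any generic sequence of postcritically finite points of $\Lambda(\Qb)$ equidistribute to $\mu$, and so do the sets $\mathcal{A}_n \cap U$.
\end{thm}

\begin{proof}
We apply Proposition \ref{criterion} to the maps $u_k$ on $\overline{\Lambda}$, with $D_k=Cd^k$, and to the set $S$ of postcritically finite points of $U$. This set is Zariski dense by Theorem \ref{closing}. The two other hypotheses are \eqref{big} and Theorem \ref{height}. This gives a measure $\mu$ on $\overline{\Lambda}(\CC)$, and the statement on generic sequences.

The sets $\mathcal{A}_n \cap U$ are Galois stable. By Theorem \ref{count}, the proportion of their points lying in a given proper closed subset tends to zero. So they equidistribute to $\mu$ as well.

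Lastly, let $Q$ be an integral form vanishing on $\overline{\Lambda} \setminus U$ but not on $\overline{\Lambda}$. By the product formula, the average of $-\log\|Q\|$ over the Galois orbit of a point $t$ with $Q(t) \neq 0$ is $O(h(t)+1)$. This is bounded on $S$. So $-\log\|Q\|$ is $\mu$-integrable, and $\mu$ is carried by $U(\CC)$.
\end{proof}

\appendix

\section{An equidistribution criterion}

We prove here the form of Yuan's equidistribution theorem used twice above. It involves a sequence of line bundles instead of a limiting one. The argument is the usual variational one, and similar statements appear in \cite{GV, YZ}.

\medskip
Let $V$ be a geometrically irreducible projective variety of dimension $m \geq 1$ over a number field $K \subset \CC$, with a fixed projective embedding. For $x \in V(\Qb)$, let $\delta_x$ be the uniform probability measure on its Galois orbit over $K$. Let $\phi_k \colon V \dashrightarrow (\PP^2)^s$ be rational maps given by forms of degree at most $D_k$, whose coefficients lie in $\mathcal{O}_K$ and have all their conjugates bounded by $e^{D_k}$. Put $L_k=\phi_k^*\mathcal{O}(1,\dots,1)$ and $\mu_k=(\phi_k^*\omega)^m/L_k^m$.

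\begin{pro}\label{criterion}
Assume that $\rho_k=L_k^m/D_k^{m-1}$ tends to infinity. Let $S \subset V(\Qb)$ be Zariski dense. Assume there is a constant $C$ such that, for each $k$, we have $h(\phi_k(x)) \leq C$ for all $x \in S$ outside a proper closed subset. Then $\mu_k$ converges to a probability measure $\mu$. For every continuous function $\psi$ and every $\epsilon>0$, the points $x \in S$ with $|\int \psi\, \mathrm{d}\delta_x-\int \psi\, \mathrm{d}\mu|>\epsilon$ are not Zariski dense.
\end{pro}

When $m=1$, the bounds involving $D_k$ are no restriction.

\begin{proof}
We use the following theorem \cite[Thm. 2.2]{Yu}. If $\bar A$ and $\bar B$ are ample hermitian line bundles on an arithmetic variety of dimension $m+1$, and $\bar A^{m+1}>(m+1)\bar A^m \bar B$, then a multiple of $\bar A-\bar B$ has a nonzero section of norm less than one. In that case $h_{\bar A} \geq h_{\bar B}$ outside a proper closed subset. This extends to nef bundles, by adding a small ample class to both.

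We may assume that $\psi$ is the restriction of a smooth function on projective space, invariant under conjugation if $K \subset \mathbb{R}$. Let $\bar{\mathcal{O}}(\psi)$ be the trivial bundle, metrized so that its height function is $x \mapsto \int \psi\, \mathrm{d}\delta_x$. On the closure of $V$ over $\mathcal{O}_K$, choose an ample $\bar M$ such that $\bar M'=\bar M+\bar{\mathcal{O}}(\psi-c)$ is ample whenever $|c| \leq \sup|\psi|+1$.

On the closure of the graph of $\phi_k$, give $L_k$ the Fubini--Study metrics. Then $\bar L_k$ is nef. By the hypothesis on the forms, $C_1 D_k \bar M-\bar L_k$ is effective for some $C_1$ independent of $k$. For an integer $1 \leq \ell \leq D_k$, put $\bar A=\bar L_k+\ell \bar M'$ and $\bar B=\ell \bar M$. Expanding, and bounding $\bar L_k$ by $C_1D_k\bar M$ in the terms of order at least two in $\ell$, we find
\[
\bar A^{m+1}-(m+1)\bar A^m\bar B \geq (m+1)\,\ell\, L_k^m \Big(\int \psi\, \mathrm{d}\mu_k-c\Big)-C_2\,\ell^2 D_k^{m-1}.
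\]
Take $\ell=\lfloor \sqrt{\rho_k}\rfloor$, which is at most $D_k$ for large $k$ because $\rho_k=O(D_k)$. Take $c=\int \psi\, \mathrm{d}\mu_k-C_2\,\ell/\rho_k$. The right-hand side is then positive. So, outside a proper closed subset,
\[
h_{\bar L_k}(x)+\ell\Big(\int \psi\, \mathrm{d}\delta_x-c\Big) \geq 0.
\]
Applying this to $\psi$ and to $-\psi$, we get
\[
\Big|\int \psi\, \mathrm{d}\delta_x-\int \psi\, \mathrm{d}\mu_k\Big| \leq \frac{C_3}{\sqrt{\rho_k}}
\]
for all $x \in S$ outside a proper closed subset depending on $k$, with $C_3$ independent of $k$. Since $S$ is Zariski dense, the sequence $\int \psi\, \mathrm{d}\mu_k$ is Cauchy. Both assertions follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} M. Baker and L. DeMarco, Preperiodic points and unlikely intersections, \emph{Duke Math. J.} 159 (2011).

\bibitem{BK1} E. Bedford and K. Kim, Dynamics of rational surface automorphisms: linear fractional recurrences, \emph{J. Geom. Anal.} 19 (2009).

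\bibitem{BK2} E. Bedford and K. Kim, Continuous families of rational surface automorphisms with positive entropy, \emph{Math. Ann.} 348 (2010).

\bibitem{BIJL} R. Benedetto, P. Ingram, R. Jones and A. Levy, Attracting cycles in $p$-adic dynamics and height bounds for postcritically finite maps, \emph{Duke Math. J.} 163 (2014).

\bibitem{BCM} C. Bisi, A. Calabri and M. Mella, On plane Cremona transformations of fixed degree, \emph{J. Geom. Anal.} 25 (2015).

\bibitem{Bl} J. Blanc, On the inertia group of elliptic curves in the Cremona group of the plane, \emph{Michigan Math. J.} 56 (2008).

\bibitem{Ca} S. Cantat, Dynamics of automorphisms of compact complex surfaces, in \emph{Frontiers in complex dynamics}, Princeton University Press, 2014.

\bibitem{CD} S. Cantat and C. Dupont, Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy, \emph{J. Eur. Math. Soc.} 22 (2020).

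\bibitem{DG} J. D\'eserti and J. Grivaux, Automorphisms of rational surfaces with positive entropy, \emph{Indiana Univ. Math. J.} 60 (2011).

\bibitem{Di} J. Diller, Cremona transformations, surface automorphisms, and plane cubics, \emph{Michigan Math. J.} 60 (2011).

\bibitem{DS} T.-C. Dinh and N. Sibony, Green currents for holomorphic automorphisms of compact K\"ahler manifolds, \emph{J. Amer. Math. Soc.} 18 (2005).

\bibitem{DH} A. Douady and J. H. Hubbard, A proof of Thurston's topological characterization of rational functions, \emph{Acta Math.} 171 (1993).

\bibitem{DF} R. Dujardin and C. Favre, The dynamical Manin--Mumford problem for plane polynomial automorphisms, \emph{J. Eur. Math. Soc.} 19 (2017).

\bibitem{FG} C. Favre and T. Gauthier, Distribution of postcritically finite polynomials, \emph{Israel J. Math.} 209 (2015).

\bibitem{GTV} T. Gauthier, J. Taflin and G. Vigny, Sparsity of postcritically finite maps of $\PP^k$ and beyond: a complex analytic approach, arXiv:2305.02246.

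\bibitem{GV} T. Gauthier and G. Vigny, Complex dynamics of birational maps of $\PP^k$ defined over a number field, arXiv:2303.12585.

\bibitem{Gr} J. Grivaux, Infinitesimal deformations of rational surface automorphisms, arXiv:1210.7163.

\bibitem{Ka} S. Kawaguchi, Projective surface automorphisms of positive topological entropy from an arithmetic viewpoint, \emph{Amer. J. Math.} 130 (2008).

\bibitem{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Le} J. Lesieutre, Tri-Coble surfaces and their automorphisms, \emph{J. Mod. Dyn.} 17 (2021).

\bibitem{MS} Y. Matsuzawa and K. Sano, On the height boundedness of periodic and preperiodic points of dominant rational self-maps on projective varieties, arXiv:2603.09010.

\bibitem{Mc} C. T. McMullen, Dynamics on blowups of the projective plane, \emph{Publ. Math. IH\'ES} 105 (2007).

\bibitem{Ue} T. Uehara, Rational surface automorphisms with positive entropy, \emph{Ann. Inst. Fourier} 66 (2016).

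\bibitem{Wa} L. Wang, Periodic points and arithmetic degrees of certain rational self-maps, arXiv:2201.12750.

\bibitem{Xi1} J. Xie, Periodic points of birational transformations on projective surfaces, \emph{Duke Math. J.} 164 (2015).

\bibitem{Xi2} J. Xie, Algebraic dynamics and recursive inequalities, arXiv:2402.12678.

\bibitem{Yu} X. Yuan, Big line bundles over arithmetic varieties, \emph{Invent. Math.} 173 (2008).

\bibitem{YZ} X. Yuan and S.-W. Zhang, Adelic line bundles on quasi-projective varieties, arXiv:2105.13587.

\end{thebibliography}

\end{document}
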